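\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ass}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\title{Coupling and gradient potential estimates for Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that the gradient of a $k$-convex function is bounded pointwise by a Wolff potential of its $k$-Hessian measure. This lifts Labutin's estimate from the solution to its gradient. It yields the optimal Lorentz condition on the data for Lipschitz regularity, and a two-sided $L^q$ estimate for the gradient. We also prove a Lipschitz estimate for rotation invariant degenerate Bellman equations with bounded data, which answers a question of Birindelli, Galise and Ishii on truncated Laplacians. Solutions of the homogeneous equations need not be differentiable, and a mirror coupling takes the place of the missing $C^{1,\alpha}$ theory.
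\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Pointwise bounds by potentials of the data are the standard substitute for a representation formula in nonlinear elliptic theory. They have been developed side by side for the $p$-Laplace equation and for the $k$-Hessian equation
\begin{equation}
\label{eq:hessian}
S_k(D^2u)=\mu,
\end{equation}
where $S_k$ is the $k$-th elementary symmetric function of the eigenvalues and $\mu$ is a measure on a domain in $\R^n$. The bounds on the solution itself are due to Kilpel\"ainen and Mal\'y~\cite{KM} in the first case and to Labutin~\cite{Labutin} in the second. For the $p$-Laplace equation they were extended to the gradient by Mingione~\cite{Mingione} and by Duzaar and Mingione~\cite{DM}. To our knowledge, the corresponding problem for~\eqref{eq:hessian} with $2\le k<n$ has remained open, as has the weaker question of whether a bounded right-hand side makes $u$ locally Lipschitz. In this paper we solve the problem by showing that every $k$-convex solution satisfies
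\begin{equation}
\label{eq:main}
|Du(x)|\le C\int_0^R\Big(\frac{\mu(B(x,t))}{t^{n-k}}\Big)^{1/k}\frac{\dd t}{t}+C\fint_{B(x,R)}|Du|
\end{equation}
for almost every $x$, with $C=C(n,k)$.

Estimate~\eqref{eq:main} has the same shape as the one in~\cite{DM}, but the two situations differ in four respects:
(1) the degeneracy of~\eqref{eq:hessian} depends on the Hessian, so a large gradient does not make the equation uniformly elliptic;
(2) the Wolff potential cannot be replaced by a Riesz potential, although for the $p$-Laplacian it can~\cite{KuM};
(3) we treat every $k$-convex function, so no particular approximation of the data has to be selected;
(4) the homogeneous equation has solutions that are not differentiable, such as $|x_1|$.

The fourth difference is the real obstacle. The usual proofs compare $u$ with solutions of the homogeneous equation on a sequence of shrinking balls, and sum the errors using the decay of the oscillation of the gradient of these solutions. Here there is no such decay. An interior Lipschitz estimate is not an adequate replacement, since it would lose a constant factor at every scale.

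We overcome this with an idea of Jacka, Mijatovi\'c and \v{S}iraj~\cite[Lemmas~7 and~8]{JMS}. They run the mirror coupling of Lindvall and Rogers~\cite{LR} for two controlled diffusions, only until the copies either meet or separate by a fixed amount. Comparing the distance with a Bessel process of dimension $1+\epsilon$, they show that failure is unlikely from nearby points, and deduce that payoffs are continuous. We view the homogeneous form of~\eqref{eq:hessian} as a Bellman equation and use the same local argument, with two changes. First, the second copy may use a different control. Rotation invariance then allows us to keep the mirror fixed, so that the distance is a martingale and the Bessel dimension is exactly one. Second, the controls are degenerate, and the first copy may move parallel to the mirror. We show that the second copy can then be given extra noise across the mirror and still be admissible (Lemmas~\ref{lem:algebra} and~\ref{lem:coupling}).

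The proof of~\eqref{eq:main} has three steps. The coupling shows that a uniform perturbation increases the Lipschitz constant of a homogeneous solution only by an \emph{additive} amount, linear in the perturbation. Next, we iterate this over scales. Finally, we bound the error at each scale by the Hessian measure. The first two steps are stated in Section~\ref{sec:bellman}, the third in Section~\ref{sec:hessian}, and all are proved in Section~\ref{sec:proofs}.

Interior gradient bounds for Hessian equations were obtained in \cite{Li}, \cite{Trudinger} and~\cite{CW} by differentiating the equation, which requires Lipschitz data. For measure data, Trudinger and Wang~\cite{TW} proved that $Du\in L^q_\loc$ for $q<nk/(n-k)$. Gradient potential estimates for fully nonlinear equations appear in~\cite{DKM} under uniform ellipticity. Several of our ingredients have precedents. Coupling has long been used for gradient estimates (see e.g.~\cite{PW}), and its analytic counterpart is the method of Ishii and Lions~\cite{IL}, \cite{PP}. Lemma~\ref{lem:algebra} is a dual form of the known principle that such operators are uniformly elliptic in the directions of negative eigenvalues, cf.~\cite{Li}, \cite{LT} and~\cite{Yuan}. Replacing $u$ by homogeneous solutions on nested balls is standard in nonlinear potential theory, see e.g.~\cite{DM} and~\cite{TW2}.

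The first two steps make no use of the special form of $S_k$. They also apply to the truncated Laplacian, the sum of the $k$ smallest (or largest) eigenvalues of the Hessian. Birindelli, Galise and Ishii~\cite{BGI} proved Lipschitz regularity for this operator when $k=1$ and left the case $k\ge2$ open. We settle it for equations without first-order terms. Section~\ref{sec:examples} contains this application and an example showing that~\eqref{eq:main} is optimal.

\section{Rotation invariant Bellman equations}
\label{sec:bellman}

Let $n\ge2$, let $\Sc$ be the space of symmetric $n\times n$ matrices, and write $a:M:=\tr(aM)$. We denote by $(u)_B$ the average of $u$ over a ball $B$, by $\Lip(u;B)$ its Lipschitz constant on $B$, and set
$$
E(u;x,r):=\frac1r\fint_{B(x,r)}|u-(u)_{B(x,r)}|.
$$
We often use that $\fint_B|u-(u)_B|\le2\fint_B|u-c|$ for any constant $c$. In particular,
\begin{equation}
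\label{eq:doubling}
E(u;x,\rho)\le 2(r/\rho)^{n+1}E(u;x,r)\qquad\text{for }\rho\le r.
\end{equation}
The actions available to the controller are covariance matrices.

\begin{ass}
\label{ass:A}
The set $A\subset\Sc$ is non-empty, compact and convex, and consists of non-negative definite matrices of trace one. Moreover, $OaO^T\in A$ for all $a\in A$ and all orthogonal matrices $O$.
\end{ass}

Define
$$
F(M):=\min_{a\in A}a:M,\qquad \Gamma:=\{M\in\Sc: F(M)\ge0\}.
$$
The function $F$ is concave and monotone, and $F(M+tI)=F(M)+t$. Averaging over the orthogonal group gives $I/n\in A$. Let $m$ be the smallest rank of a matrix in $A$, and put
$$
c_A:=\min_{a\in A}\{\text{the $m$-th largest eigenvalue of }a\}.
$$
By compactness, $c_A\in(0,1]$. Unless stated otherwise, $C$ denotes constants that depend only on $n$ and $c_A$.

\begin{remark}
No ellipticity is assumed. Indeed, $A$ contains singular matrices in all the examples of interest.
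\end{remark}

We call $u$ \emph{$A$-subharmonic} if it is subharmonic in the classical sense (in particular, upper semicontinuous and locally integrable) and $a:D^2u\ge0$ in the sense of distributions for all $a\in A$. Sums of such functions are $A$-subharmonic, and all of them belong to $W^{1,1}_\loc$. If $\chi_t$ is a standard radial mollifier, then $D^2(u*\chi_t)\in\Gamma$ and $u*\chi_t\downarrow u$ pointwise as $t\downarrow0$. A continuous function $\phi$ is a \emph{supersolution} if $F(D^2\phi)\le0$ in the viscosity sense. That is, $F(D^2\psi(x))\le0$ whenever $\psi\in C^2$ and $\psi-\phi$ has a local maximum at $x$.

Let $B$ be a ball and $g\in C(\partial B)$. For $\delta\in(0,1)$, set $A_\delta:=(1-\delta)A+\delta I/n\subset A$. The Bellman equation
\begin{equation}
\label{eq:hdelta}
\min_{a\in A_\delta}a:D^2h_\delta=0\quad\text{in }B,\qquad h_\delta=g\quad\text{on }\partial B,
\end{equation}
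is concave and uniformly elliptic. By the Evans--Krylov theory, it has a unique solution $h_\delta\in C^2(B)\cap C(\bar B)$, see \cite[Ch.~6 and~9]{CC} or \cite[Sec.~17.5]{GT}. The sets $A_\delta$ grow as $\delta$ decreases. Hence, by the comparison principle, the functions $h_\delta$ decrease as $\delta\downarrow0$ and stay between $\min g$ and $\max g$. We define
$$
\Hc_Bg:=\lim_{\delta\downarrow0}h_\delta.
$$
These functions are our solutions of the homogeneous equation. The coupling gives the following property of them.

\begin{proposition}
\label{prop:stability}
Let Assumption~\ref{ass:A} hold, let $h=\Hc_Bg$ and $\bar B(z,3\rho)\subset B$. Suppose that, for some $L,\eps\ge0$,
$$
|h(x)-h(y)|\le L|x-y|+\eps\qquad\text{for all }x,y\in B(z,3\rho).
$$
Then
$$
\Lip(h;B(z,\rho))\le L+\Big(1+\frac1{c_A}\Big)\frac{\eps}{\rho}.
$$
\end{proposition}

\begin{remark}
For $L=0$ this is an interior gradient estimate. What matters below is that the coefficient of $L$ equals one, so that the proposition can be applied at infinitely many scales.
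\end{remark}

The next result carries out this iteration. The function $w_j$ measures how far $u$ is from solving the homogeneous equation at the $j$-th scale.

\begin{thm}
\label{thm:iteration}
Let Assumption~\ref{ass:A} hold, and put $r_j:=3^{-j}R$ and $B_j:=B(x,r_j)$ for $j\ge0$. Let $u\in C(\bar B_0)$ be $A$-subharmonic in $B_0$. Suppose that for each $j$ there is $w_j\in C(\bar B_j)$, vanishing on $\partial B_j$, such that $w_j$ is $A$-subharmonic and $u-w_j$ is a supersolution in $B_j$. Then, for $0<\rho\le R$,
$$
E(u;x,\rho)\le C\,E(u;x,R)+C\sum_{j:\,r_j\ge\rho}\frac1{r_j}\fint_{B_j}|w_j|.
$$
\end{thm}

For bounded data the $w_j$ can be taken to be paraboloids, with the following outcome.

\begin{thm}
\label{thm:bounded}
Let Assumption~\ref{ass:A} hold. Let $\Omega$ be a bounded domain, and let $u\in C(\bar\Omega)$ satisfy $-K\le F(D^2u)\le K$ in $\Omega$ in the viscosity sense.
\begin{enumerate}
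\item[(i)] If $B(z,R)\subset\Omega$, then $\Lip(u;B(z,R/2))\le C\big(R^{-1}\osc_{B(z,R)}u+KR\big)$.
\item[(ii)] Suppose that $\Omega$ is convex and that each point of $\partial\Omega$ lies on the boundary of a ball of radius $R_0$ containing $\Omega$. If $u=0$ on $\partial\Omega$, then $\Lip(u;\Omega)\le CKR_0$.
\end{enumerate}
\end{thm}

\section{The $k$-Hessian equation}
\label{sec:hessian}

Fix $1\le k\le n$ and let $\Gamma_k:=\{M\in\Sc:S_j(M)\ge0\text{ for }1\le j\le k\}$. This is a closed convex cone containing the non-negative definite matrices, and $S_k^{1/k}$ is concave, hence superadditive, on it~\cite{Garding}, \cite{CNS}. In this section we take
$$
A:=\{a\in\Sc:\tr a=1\text{ and }a:M\ge0\text{ for all }M\in\Gamma_k\}.
$$
Assumption~\ref{ass:A} holds, $c_A$ depends only on $n$ and $k$, and $\Gamma=\Gamma_k$ by the bipolar theorem. The $A$-subharmonic functions are the \emph{$k$-convex} functions of~\cite[Sec.~2]{TW}.

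The main theorem of~\cite{TW} assigns to each $k$-convex $u$ a Radon measure $\mu_k[u]$ with two properties. It equals $S_k(D^2u)\dd x$ when $u\in C^2$. Moreover, it is \emph{weakly continuous}: $\mu_k[u_i]\to\mu_k[u]$ weakly whenever $k$-convex functions $u_i$ converge to $u$ in $L^1_\loc$. Equation~\eqref{eq:hessian} means that $\mu_k[u]=\mu$. Write
$$
\W(x,R):=\int_0^R\Big(\frac{\mu(B(x,t))}{t^{n-k}}\Big)^{1/k}\frac{\dd t}{t}.
$$
In the usual notation, this is the Wolff potential $\W^\mu_{k/(k+1),\,k+1}(x,R)$. Labutin's estimate for $u$ has $t^{n-2k}$ in place of $t^{n-k}$. The following is our main result.

\begin{thm}
\label{thm:main}
Let $u$ be $k$-convex in $\Omega$, let $\mu=\mu_k[u]$ and $\bar B(x,R)\subset\Omega$. There is $C=C(n,k)$ such that
\begin{equation}
\label{eq:scales}
E(u;x,\rho)\le C\,E(u;x,R)+C\int_\rho^R\Big(\frac{\mu(B(x,t))}{t^{n-k}}\Big)^{1/k}\frac{\dd t}{t}\qquad\text{for }0<\rho\le R.
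\end{equation}
If $x$ is a Lebesgue point of $Du$, then
\begin{equation}
\label{eq:pointwise}
|Du(x)|\le C\,\W(x,R)+C\,E(u;x,R).
\end{equation}
\end{thm}

Estimate~\eqref{eq:main} follows from~\eqref{eq:pointwise} by Poincar\'e's inequality. The integrability of $Du$ is thus reduced to that of a potential. Recall that $f$ belongs to the Lorentz space $L^{p,s}$ if $\int_0^\infty(t^{1/p}f^*(t))^s\dd t/t<\infty$, where $f^*$ is the decreasing rearrangement of $|f|$, and that $L^{p,\infty}$ is weak $L^p$.

\begin{corollary}
\label{cor:integrability}
Let $1\le k<n$, let $u$ be $k$-convex in $\Omega$ and $\mu=\mu_k[u]$.
\begin{enumerate}
\item[(i)] We always have $Du\in L^{nk/(n-k),\infty}_\loc$.
\item[(ii)] If $\mu$ has a density in $L^p_\loc$, where $1<p<n/k$, then $Du\in L^{nkp/(n-kp)}_\loc$.
\item[(iii)] If $\mu$ has a density in $L^{n/k,1/k}_\loc$, then $u$ is locally Lipschitz. In particular, this is so for densities in $L^p_\loc$ with $p>n/k$.
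\end{enumerate}
\end{corollary}

On the whole space, the norm of the gradient is determined up to constants by the Riesz potential $I_k\mu(x):=\int|x-y|^{k-n}\dd\mu(y)$.

\begin{thm}
\label{thm:equivalence}
Let $1\le k<n$ and $k<q<\infty$. Let $u$ be $k$-convex in $\R^n$ with $\fint_{B(0,R)}|u|=o(R)$ as $R\to\infty$, and let $\mu=\mu_k[u]$. Then, for some $C=C(n,k,q)$,
$$
C^{-1}\|I_k\mu\|_{L^{q/k}}\le\|Du\|_{L^q}^k\le C\|I_k\mu\|_{L^{q/k}}.
$$
\end{thm}

\begin{remark}
For $k\ge2$, the mollifications of $|x_1|$ have Hessians of rank at most one, so $\mu_k[|x_1|]=0$. Hence no smallness condition on $\mu$ can upgrade Corollary~\ref{cor:integrability}(iii) to continuity of the gradient.
\end{remark}

\section{Examples}
\label{sec:examples}

\subsection{Operators satisfying Assumption~\ref{ass:A}}

Let $\lambda_1(M)\le\dots\le\lambda_n(M)$ be the eigenvalues of $M$. The truncated Laplacians are $\mathcal P_k^-(M):=\lambda_1(M)+\dots+\lambda_k(M)$ and $\mathcal P_k^+(M):=-\mathcal P_k^-(-M)$. By Ky Fan's principle, $\mathcal P^-_k=kF$ for
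$$
A=\{a\in\Sc:0\le a\le I/k,\ \tr a=1\}.
$$
Theorem~\ref{thm:bounded}, applied to $u$ or $-u$, therefore shows that viscosity solutions of $\mathcal P_k^\pm(D^2u)=f$ with $f$ bounded are locally Lipschitz, for every $k$. For zero boundary data they are Lipschitz up to the boundary in the uniformly convex (``hula hoop'') domains of~\cite{BGI}.

More generally, let $G$ be non-negative, concave and homogeneous of degree one on $\Gamma$, with $G(I)>0$. Since $M-F(M)I\in\Gamma$, superadditivity gives $0\le F(M)\le G(M)/G(I)$ on $\Gamma$. Thus admissible solutions of $G(D^2u)=f$ satisfy an interior gradient estimate that involves $f$ only through $\sup f$. The Hessian quotients $G=(S_k/S_l)^{1/(k-l)}$, $0\le l<k$, are examples.

\subsection{Optimality of the potential}

For $k<n$, the fundamental solution has $|Du|\asymp|x|^{1-n/k}\asymp\W(x,\infty)$. Hence the exponents in~\eqref{eq:main} and in Corollary~\ref{cor:integrability}(i) cannot be improved. We now show that the contributions of different scales really do add up.

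\begin{proposition}
\label{prop:optimal}
Let $2\le k<n$. There is a continuous $k$-convex function on $\R^n$ that is not Lipschitz near the origin, and whose Hessian measure on $B(0,1)$ has a density $f$ belonging to $L^{n/k,s}$ for every $s>1/k$.
\end{proposition}

\begin{remark}
The second index in Corollary~\ref{cor:integrability}(iii) is therefore sharp. Taking $s=1$ and using the Hardy--Littlewood rearrangement inequality, we see that $I_k(f1_{B(0,1)})$ is bounded. So $\W$ cannot be replaced in~\eqref{eq:pointwise} by the $k$-th root of a truncated Riesz potential.
\end{remark}

\begin{proof}
Let $\psi\ge0$ be smooth on $[0,\infty)$, equal to one near zero and to zero on $[1/2,\infty)$. Define a smooth radial function $\phi$ by $\phi'(r)=(r^{k-n}\int_0^r\psi(t)t^{n-1}\dd t)^{1/k}$. For radial functions,
$$
S_j(D^2\phi)=\tbinom{n-1}{j-1}(\phi'/r)^{j-1}\big(\phi''+\tfrac{n-j}{j}\,\phi'/r\big).
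$$
Hence $S_k(D^2\phi)$ is a positive multiple of $\psi(|x|)$, and $\phi$ is $k$-convex. Moreover, $|D^i\phi(z)|\le C(1+|z|)^{2-i-n/k}$ for $i=1,2$.

Choose $p>n/k$ and $0<\gamma<\min\{1,n/k-1\}$ such that $(k-1)p(1+\gamma)<n$. For radii with $r_1\le1/2$ and $r_{j+1}\le r_j/4$, put
$$
\phi_j(x):=\frac{r_j}{j}\big(\phi(x/r_j-e_1)-\phi(-e_1)\big),\qquad u_N:=\sum_{j\le N}\phi_j,
$$
where $e_1$ is the first basis vector. Since $1+|x/r_j-e_1|\ge|x|/r_j$, we have
\begin{equation}
\label{eq:bumps}
|\phi_j(x)|\le Cr_j^\gamma|x|^{1-\gamma},\qquad|D^2\phi_j(x)|\le Cr_j^\gamma|x|^{-1-\gamma}.
\end{equation}
So $u_N$ converges locally uniformly to a $k$-convex function $u$ with $u(0)=0$. Each $\phi_j(-te_1)$ is non-negative for $t>0$ and has derivative $\phi'(1)/j$ at $t=0$. Therefore $u(-te_1)/t\to\infty$ as $t\downarrow0$.

Let $g_N:=S_k(D^2u_N)-S_k(D^2u_{N-1})-S_k(D^2\phi_N)$. This is a sum of terms of degree between $1$ and $k-1$ in $D^2\phi_N$, with bounded coefficients determined by $r_1,\dots,r_{N-1}$. By~\eqref{eq:bumps}, we can choose $r_N$ inductively so that $\|g_N\|_{L^p(B(0,1))}\le2^{-N}$. Weak continuity then shows that $\mu_k[u]$ has the density $f=\sum_jg_j+f_0$ on $B(0,1)$, where $f_0:=\sum_jS_k(D^2\phi_j)$.

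The first sum lies in $L^p(B(0,1))$, hence in every $L^{n/k,s}$. The $j$-th term of $f_0$ is at most $C(jr_j)^{-k}$ and is supported in $\bar B(r_je_1,r_j/2)$. These balls are disjoint and the heights $(jr_j)^{-k}$ increase. If $v_j\le Cr_j^n$ is the total volume of the balls with index at least $j$, then $f_0^*\le C(jr_j)^{-k}$ on $[v_{j+1},v_j)$, and $f_0^*=0$ beyond $v_1$. Thus $\int_0^\infty(t^{k/n}f_0^*(t))^s\dd t/t\le C_s\sum_jj^{-ks}$, which is finite for $s>1/k$.
\end{proof}

\section{Proofs}
\label{sec:proofs}

\subsection{Auxiliary results - Bellman equations}

\subsubsection{A mirror coupling for degenerate controls}

Fix a unit vector $e\in\R^n$. Let $P:=I-ee^T$ be the projection onto the mirror $e^\perp$, let $H:=I-2ee^T$ be the reflection in it, and write $a_e:=\langle ae,e\rangle$. The first lemma says that an action with little variance across the mirror may be given more, while its component along the mirror is left unchanged.

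\begin{lemma}
\label{lem:algebra}
If $a\in A$ and $a_e<c_A$, then $b:=PaP+c_A\,ee^T$ is a positive multiple of an element of $A$.
\end{lemma}

\begin{proof}
The cone generated by $A$ is closed and convex, and its dual cone is $\Gamma$. As $b\neq0$, it suffices to prove that $b:M\ge0$ for each $M\in\Gamma$. Put $\kappa:=-\langle Me,e\rangle$. By convexity and invariance,
$$
\bar a:=\tfrac12(a+HaH)=PaP+a_e\,ee^T\in A,\qquad\bar M:=\tfrac12(M+HMH)=PMP-\kappa\,ee^T\in\Gamma.
$$
If $\kappa\le0$, then $b:M=\bar a:M-(c_A-a_e)\kappa\ge0$.

Assume that $\kappa>0$. Let $\lambda_1\le\dots\le\lambda_{n-1}$ and $\beta_1\ge\dots\ge\beta_{n-1}$ be the eigenvalues of $PMP$ and $PaP$, respectively, on $e^\perp$. The matrix $\bar M$ has fewer than $m$ negative eigenvalues. Otherwise we could rotate an element of $A$ of rank $m$ so that its range lies in the negative eigenspace of $\bar M$, which would give $F(\bar M)<0$. Since $-\kappa$ is a negative eigenvalue of $\bar M$, it follows that $m\ge2$ and $\lambda_{m-1}\ge0$. The matrix $\bar a$ has at least $m$ eigenvalues not smaller than $c_A$, so $\beta_{m-1}\ge c_A>a_e$.

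Rotate $\bar a$ so that it is diagonal in an eigenbasis of $\bar M$, pairing $\beta_i$ with $\lambda_i$ for $i\ne m-1$, $a_e$ with $\lambda_{m-1}$, and $\beta_{m-1}$ with $-\kappa$. The rotated matrix is in $A$, so
$$
0\le\sum_{i\neq m-1}\beta_i\lambda_i+a_e\lambda_{m-1}-\beta_{m-1}\kappa\le\sum_{i=1}^{n-1}\beta_i\lambda_i-c_A\kappa.
$$
The two sequences are oppositely ordered, so the trace inequality for symmetric matrices gives $\sum_i\beta_i\lambda_i\le PaP:PMP$. Hence $0\le PaP:PMP-c_A\kappa=b:M$.
\end{proof}

Let $Y$ be a continuous martingale in $\R^n$ with $Y_0=y$ and $\mathrm{d}\langle Y\rangle_t=a_t\dd t$, where $a_t\in A$ is progressively measurable. Let $\beta$ be an independent scalar Brownian motion. For $0<s<\rho$, put $x:=y+se$ and define
\begin{equation}
\label{eq:coupling}
X_t:=x+\int_0^t1_{\{(a_r)_e\ge c_A\}}H\dd Y_r+\int_0^t1_{\{(a_r)_e<c_A\}}\big(P\dd Y_r+\sqrt{c_A}\,e\dd\beta_r\big).
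\end{equation}
Thus $X$ moves as the mirror image of $Y$ whenever $Y$ diffuses across the mirror at rate at least $c_A$. The next lemma is our counterpart of~\cite[Lemma~7]{JMS}.

\begin{lemma}
\label{lem:coupling}
The covariance rate of $X$ is always a positive multiple of an element of $A$, and $X-Y=Ze$ for a scalar martingale $Z$. The stopping time
$$
\tau:=\inf\{t\ge0:Z_t\in\{0,\rho\}\text{ or }|Y_t-y|=\rho\}
$$
satisfies
$$
\E\tau\le\frac{s\rho}{c_A},\qquad\E Z_\tau=s,\qquad\p(Z_\tau>0)\le\Big(1+\frac1{c_A}\Big)\frac s\rho.
$$
\end{lemma}

\begin{proof}
In the first regime of~\eqref{eq:coupling}, the covariance rate of $X$ is $Ha_tH\in A$ and $\mathrm{d}X-\mathrm{d}Y=-2\langle e,\mathrm{d}Y\rangle e$. In the second, the rate is $Pa_tP+c_Aee^T$, which is covered by Lemma~\ref{lem:algebra}, and $\mathrm{d}X-\mathrm{d}Y=(\sqrt{c_A}\dd\beta-\langle e,\mathrm{d}Y\rangle)e$. Hence $X-Y=Ze$, where $Z$ is a martingale with $Z_0=s$ and $c_A\le\mathrm{d}\langle Z\rangle_t/\mathrm{d}t\le4$.

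Since $0\le Z\le\rho$ up to time $\tau$, optional stopping gives
$$
c_A\,\E(\tau\wedge t)\le\E Z_{\tau\wedge t}^2\le\rho\,\E Z_{\tau\wedge t}=\rho s.
$$
This proves the first claim, and the second follows by bounded convergence. If $Z_\tau>0$, then $Z_\tau=\rho$ or $|Y_\tau-y|=\rho$. The first event has probability at most $s/\rho$. As $\tr a_t=1$, the second has probability at most $\rho^{-2}\E|Y_\tau-y|^2=\rho^{-2}\E\tau\le s/(c_A\rho)$.
\end{proof}

\subsubsection{A comparison principle}

\begin{lemma}
\label{lem:comparison}
Let $w$ be upper semicontinuous on $\bar B$ and $A$-subharmonic in the ball $B$.
\begin{enumerate}
\item[(i)] If $\phi\in C(\bar B)$ is a supersolution in $B$ and $w\le\phi$ on $\partial B$, then $w\le\phi$ in $B$.
\item[(ii)] The function $\Hc_Bg$ is upper semicontinuous on $\bar B$, equals $g$ on $\partial B$, and is $A$-subharmonic in $B$. If $w\le g$ on $\partial B$, then $w\le\Hc_Bg$ in $B$.
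\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $w(x_1)>\phi(x_1)$ for some $x_1\in B$. For small $\eta>0$, the function $G:=w+\eta|\cdot|^2-\phi$ satisfies $G(x_1)>\max_{\partial B}G$. By upper semicontinuity, $G(x_1)>\max_{\partial B'}G$ for a slightly smaller concentric ball $B'\ni x_1$. The continuous functions $G_t:=w*\chi_t+\eta|\cdot|^2-\phi$ decrease to $G$ on $\bar B'$, so $\max_{\partial B'}G_t\downarrow\max_{\partial B'}G$. For small $t$, the maximum of $G_t$ over $\bar B'$ is therefore attained in $B'$. At that point $F(D^2(w*\chi_t))+2\eta\le0$, which contradicts $D^2(w*\chi_t)\in\Gamma$.

(ii) Each $h_\delta$ in~\eqref{eq:hdelta} is subharmonic, because $I/n\in A_\delta$. It also satisfies $((1-\delta)a+\delta I/n):D^2h_\delta\ge0$ for all $a\in A$. Passing to the bounded decreasing limit gives the first statement. Since $A_\delta\subset A$, each $h_\delta$ is a supersolution. Hence $w\le h_\delta$ by~(i), and we let $\delta\downarrow0$.
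\end{proof}

\subsection{Proofs of results in Section~\ref{sec:bellman}}

\begin{proof}[Proof of Proposition~\ref{prop:stability}]
Let $x,y\in B(z,\rho)$ and $s:=|x-y|>0$. If $s\ge\rho$, the required bound on $h(x)-h(y)$ follows from the hypothesis. So assume that $s<\rho$, and put $e:=(x-y)/s$.

Fix $\delta\in(0,1)$ and $\eta>0$. As $D^2h_\delta$ is continuous, a minimiser $a$ in~\eqref{eq:hdelta} at a given point satisfies $a:D^2h_\delta\le\eta$ near that point. The set $A_\delta$ is convex. A partition of unity therefore yields a smooth Markov policy $\pi:\R^n\to A_\delta$, constant outside a compact set, with $\pi:D^2h_\delta\le\eta$ on $\bar B(y,\rho)$. Since $\pi\ge\delta I/n$, its square root is Lipschitz. Let $Y$ solve $\mathrm{d}Y=\pi(Y)^{1/2}\dd W$, $Y_0=y$, for a Brownian motion $W$ in $\R^n$. Let $X$, $Z$ and $\tau$ be as in Lemma~\ref{lem:coupling}. Up to time $\tau$, both $X$ and $Y$ stay in $\bar B(y,2\rho)\subset B(z,3\rho)$.

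By $h\le h_\delta$ and It\^o's formula,
$$
\E h(Y_\tau)\le\E h_\delta(Y_\tau)\le h_\delta(y)+\tfrac\eta2\,\E\tau.
$$
For small $t$, the function $h*\chi_t$ is smooth near $\bar B(y,2\rho)$ and its Hessian lies in $\Gamma$. By the first assertion of Lemma~\ref{lem:coupling} and It\^o's formula, $(h*\chi_t)(x)\le\E(h*\chi_t)(X_\tau)$. Letting $t\downarrow0$ gives $h(x)\le\E h(X_\tau)$.

The difference $h(X_\tau)-h(Y_\tau)$ vanishes if $Z_\tau=0$, and is at most $LZ_\tau+\eps$ otherwise. Hence
$$
h(x)-h_\delta(y)\le L\,\E Z_\tau+\eps\,\p(Z_\tau>0)+\tfrac\eta2\,\E\tau\le Ls+\Big(1+\frac1{c_A}\Big)\frac{\eps s}\rho+\frac{\eta s\rho}{2c_A}.
$$
Let $\eta\downarrow0$ and then $\delta\downarrow0$. Exchanging $x$ and $y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iteration}]
\emph{Step 1: a mean value inequality.} We claim that, if $h=\Hc_Bg$ with $B=B(z,r)$, and $c\in\R$, then
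\begin{equation}
\label{eq:meanvalue}
\sup_{B(z,r/2)}|h-c|\le C\fint_B|h-c|.
\end{equation}
The function $h$ is bounded, so it is locally Lipschitz by Proposition~\ref{prop:stability} with $L=0$. Let $d(y)$ be the distance from $y$ to $\partial B$. Then $d^n|h-c|$ attains its maximum over $B$ at some point $y_0$. Put $d_0:=d(y_0)$ and $N:=|h(y_0)-c|$. On $B(y_0,d_0/2)$ we have $|h-c|\le2^nN$. By Proposition~\ref{prop:stability}, $\Lip(h;B(y_0,d_0/6))\le CN/d_0$. So $|h-c|\ge N/2$ on a ball of radius $d_0/C$ centred at $y_0$, and $d_0^nN\le C\int_B|h-c|$. This gives~\eqref{eq:meanvalue}.

\emph{Step 2: consecutive replacements are uniformly close.} Put $v_j:=\Hc_{B_j}u$ and $\eps_j:=r_j^{-1}\fint_{B_j}|w_j|$. We have $w_j\le0$ by the maximum principle, and Lemma~\ref{lem:comparison} gives
\begin{equation}
\label{eq:sandwich}
u\le v_j\le u-w_j\qquad\text{in }B_j.
\end{equation}
Let $\tilde w_j:=\Hc_{B_{j+1}}w_j$, so that $w_j\le\tilde w_j\le0$ in $B_{j+1}$. We claim that
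\begin{equation}
\label{eq:consecutive}
v_j+\tilde w_j\le v_{j+1}\le v_j\qquad\text{in }B_{j+1}.
\end{equation}
Indeed, $v_j+\tilde w_j$ is $A$-subharmonic in $B_{j+1}$. On $\partial B_{j+1}$ it equals $v_j+w_j$, which is at most $u$ by~\eqref{eq:sandwich}. So Lemma~\ref{lem:comparison}(ii) gives the first inequality. For the second, the functions $h_\delta$ that decrease to $v_j$ are supersolutions and dominate $u$ on $\partial B_{j+1}$. By Lemma~\ref{lem:comparison}(i), they dominate $v_{j+1}$.

Combining~\eqref{eq:consecutive} with~\eqref{eq:meanvalue} for $\tilde w_j$, we obtain
\begin{equation}
\label{eq:close}
\sup_{B_{j+2}}|v_{j+1}-v_j|\le\sup_{B_{j+2}}|\tilde w_j|\le C\fint_{B_{j+1}}|w_j|\le Cr_j\eps_j.
\end{equation}

\emph{Step 3: summation.} Let $L_j:=\Lip(v_j;B_{j+2})$. By~\eqref{eq:close},
$$
|v_{j+1}(y)-v_{j+1}(y')|\le L_j|y-y'|+Cr_j\eps_j\qquad\text{for }y,y'\in B_{j+2}.
$$
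Proposition~\ref{prop:stability} with $\rho=r_{j+3}$ therefore yields
$$
L_{j+1}\le L_j+C\eps_j.
$$
To bound $L_0$, take $c:=(u)_{B_0}$. Apply Proposition~\ref{prop:stability} with $L=0$, followed by~\eqref{eq:meanvalue} and~\eqref{eq:sandwich}:
$$
L_0\le\frac CR\sup_{B_1}|v_0-c|\le\frac CR\fint_{B_0}|v_0-c|\le C\big(E(u;x,R)+\eps_0\big).
$$
By~\eqref{eq:sandwich} again, $\fint_{B_{j+2}}|u-v_j(x)|\le L_jr_{j+2}+9^nr_j\eps_j$. Consequently
$$
E(u;x,r_{j+2})\le C(L_j+\eps_j)\le C\,E(u;x,R)+C\sum_{i\le j}\eps_i.
$$
For $r_{j+3}<\rho\le r_{j+2}$, the theorem follows from this and~\eqref{eq:doubling}. For $\rho>r_2$, it follows from~\eqref{eq:doubling} alone.
\end{proof}

We record one more fact. If $u\in W^{1,1}_\loc$ and $x$ is a Lebesgue point of $Du$, then Poincar\'e's inequality for $u(y)-\langle Du(x),y\rangle$ gives
\begin{equation}
\label{eq:lebesgue}
\lim_{\rho\downarrow0}E(u;x,\rho)=c_n|Du(x)|,\qquad c_n:=\fint_{B(0,1)}|y_1|\dd y.
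\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
(i) The function $U:=u+K|\cdot-z|^2/2$ satisfies $0\le F(D^2U)\le2K$ in the viscosity sense. In particular, $a:D^2U\ge0$ in the viscosity sense for each $a\in A$. If $a$ is positive definite, this says that $U$ is subharmonic after a linear change of variables, so the inequality also holds for distributions. Such matrices are dense in $A$ and include $I/n$. Hence $U$ is $A$-subharmonic.

For $x\in B(z,R/2)$, apply Theorem~\ref{thm:iteration} to $U$ on $B(x,R/4)$, with $w_j:=K(|\cdot-x|^2-r_j^2)$. Since $|w_j|\le Kr_j^2$, we get $E(U;x,\rho)\le C(R^{-1}\osc_{B(z,R)}u+KR)$ for all $\rho\le R/4$. By~\eqref{eq:lebesgue}, the same bound holds for $|DU|$, and hence for $|Du|$, almost everywhere in $B(z,R/2)$.

(ii) Let $x\in\Omega$ be at distance $d$ from $\partial\Omega$. Choose a ball $B(z,R_0)\supset\Omega$ whose boundary contains a point of $\partial\Omega$ nearest to $x$. For $K'>K$, put $\phi:=K'(R_0^2-|\cdot-z|^2)/2$. Since $F(\pm D^2\phi)=\mp K'$, the function $u-\phi$ has no local maximum in $\Omega$, and $u+\phi$ has no local minimum there. Hence $|u|\le\phi$ in $\Omega$, and letting $K'\downarrow K$ gives $|u(x)|\le KR_0d$. As $x$ was arbitrary, $|u|\le2KR_0d$ on $B(x,d)$. Part~(i) now gives $\Lip(u;B(x,d/2))\le CKR_0$, and the claim follows because $\Omega$ is convex.
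\end{proof}

\subsection{Auxiliary results - the $k$-Hessian equation}

The following consequence of the divergence structure of $S_k$ is classical, cf.~\cite{Reilly}.

\begin{lemma}
\label{lem:mass}
Let $B$ be a ball of radius $r$, and let $w\in C^\infty(\bar B)$ be $k$-convex with $w=0$ on $\partial B$. Then
$$
\frac1r\fint_B|w|\le C\Big(r^{k-n}\int_BS_k(D^2w)\Big)^{1/k}.
$$
\end{lemma}

\begin{proof}
We may assume that $B$ is centred at the origin. Since $w\le0$, on $\partial B$ we have $Dw=|Dw|\nu$, where $\nu$ is the outer normal. There, the restriction of $D^2w$ to $\nu^\perp$ is $|Dw|/r$ times the identity. The matrix $S_k^{ij}:=(\partial S_k/\partial M_{ij})(D^2w)$ is divergence free~\cite{Reilly}, so $kS_k(D^2w)=\sum_{i,j}\partial_i(S_k^{ij}\partial_jw)$. Moreover, $\sum_{i,j}S_k^{ij}\nu_i\nu_j$ equals $S_{k-1}$ of the restriction of $D^2w$ to $\nu^\perp$. Therefore
$$
k\int_BS_k(D^2w)=\binom{n-1}{k-1}r^{1-k}\int_{\partial B}|Dw|^k.
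$$
On the other hand, Green's formula and $\Delta w\ge0$ give
$$
\int_B|w|=\int_B\frac{r^2-|y|^2}{2n}\,\Delta w(y)\dd y\le\frac{r^2}{2n}\int_{\partial B}|Dw|.
$$
Hence $r^{-1}\fint_B|w|\le\frac12\fint_{\partial B}|Dw|$, and the lemma follows from H\"older's inequality.
\end{proof}

\subsection{Proofs of results in Section~\ref{sec:hessian}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:doubling}, we may assume that $\rho\le R/2$. Put $r_j:=3^{-j}R/2$ and $B_j:=B(x,r_j)$. For small $t>0$, the function $u_t:=u*\chi_t+t|\cdot|^2$ is smooth and $k$-convex near $\bar B(x,R)$, and $f_t:=S_k(D^2u_t)$ is positive there.

We use the existence theorem of Caffarelli, Nirenberg and Spruck~\cite{CNS}: on a ball, the equation $S_k(D^2w)=f$ with $f$ smooth and positive up to the boundary has a $k$-convex solution that is smooth up to the boundary and vanishes on it. Let $w_j$ be this solution on $B_j$ with $f=f_t$.

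We claim that $u_t-w_j$ is a supersolution. If not, then $F(D^2u_t-D^2w_j)=\eta>0$ at some point. At that point $D^2u_t=D^2w_j+M+\eta I$ with $M\in\Gamma_k$. Superadditivity gives $S_k^{1/k}(D^2u_t)\ge S_k^{1/k}(D^2w_j)+\eta$, which is impossible since both Hessians have $S_k$ equal to $f_t$.

Theorem~\ref{thm:iteration} and Lemma~\ref{lem:mass} now yield
$$
E(u_t;x,\rho)\le C\,E(u_t;x,R/2)+C\sum_{j:\,r_j\ge\rho}\Big(r_j^{k-n}\int_{B_j}f_t\Big)^{1/k}.
$$
The sum is finite. As $t\downarrow0$, we have $u_t\to u$ in $L^1_\loc$, so weak continuity gives $\limsup\int_{B_j}f_t\le\mu(\bar B_j)$. Furthermore,
$$
\big(r_j^{k-n}\mu(\bar B_j)\big)^{1/k}\le C\int_{r_j}^{2r_j}\Big(\frac{\mu(B(x,r))}{r^{n-k}}\Big)^{1/k}\frac{\dd r}r.
$$
The intervals $(r_j,2r_j)$ with $r_j\ge\rho$ are disjoint subsets of $(\rho,R)$. Together with~\eqref{eq:doubling}, this proves~\eqref{eq:scales}. Letting $\rho\downarrow0$ and using~\eqref{eq:lebesgue}, we obtain~\eqref{eq:pointwise}.
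\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integrability}]
Fix a compact subset of $\Omega$, and $R>0$ such that its closed $R$-neighbourhood lies in $\Omega$. The term $E(u;x,R)$ is bounded on the compact set, so it suffices to estimate $\W(\cdot,R)$ there. We may thus replace $\mu$ by its restriction to this neighbourhood.

For (i) and (ii) we use Hedberg's argument, see~\cite[Sec.~3.1]{AH}. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. In case~(i), put $p:=1$ and let $N$ be the mass of $\mu$. In case~(ii), let $N$ be the $L^p$ norm of its density. Then $\mu(B(x,t))\le C\min\{t^n\mathcal M\mu(x),\,Nt^{n-n/p}\}$. Splitting the integral that defines $\W$ at $T>0$ gives
$$
\W(x,R)\le C_p\big(T\,\mathcal M\mu(x)^{1/k}+N^{1/k}T^{1-n/(kp)}\big).
$$
With $T=(N/\mathcal M\mu(x))^{p/n}$, we get $\W(x,R)\le C_pN^{p/n}\mathcal M\mu(x)^{(n-kp)/(nk)}$. Claims (i) and (ii) follow from the weak and strong forms of the maximal theorem.

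For (iii), let $f$ be the density and $f^{**}(s):=s^{-1}\int_0^sf^*$. Since $\mu(B)\le|B|f^{**}(|B|)$ for every ball $B$,
$$
\W(x,R)\le C\int_0^\infty\big(s^{k/n}f^{**}(s)\big)^{1/k}\frac{\dd s}s.
$$
As $n/k>1$, replacing $f^*$ by $f^{**}$ gives an equivalent quasi-norm on $L^{n/k,1/k}$, so the integral is finite. Thus $Du\in L^\infty_\loc$. Since $u$ is everywhere the limit of its mollifications, it is locally Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivalence}]
We use three known inequalities, in which $\mathcal M_k\mu(x):=\sup_{t>0}t^{k-n}\mu(B(x,t))$ and $k<q<\infty$.
\begin{enumerate}
\item[(a)] $\|\W(\cdot,\infty)\|_{L^q}^k\le C\|I_k\mu\|_{L^{q/k}}$, see~\cite[Prop.~5.1]{PV}.
\item[(b)] $\|I_k\mu\|_{L^{q/k}}\le C\|\mathcal M_k\mu\|_{L^{q/k}}$. This is the Muckenhoupt--Wheeden inequality, see~\cite[Thm~3.6.1]{AH}.
\item[(c)] If $v\le0$ is $k$-convex in $B(x,2t)$, then $\mu_k[v](B(x,t))\le Ct^{n-2k}\big(\fint_{B(x,2t)}|v|\big)^k$. This is~\cite[Thm~3.1]{TW}, rescaled and extended to non-smooth $v$ by weak continuity.
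\end{enumerate}
The growth assumption implies that $E(u;x,R)\to0$ as $R\to\infty$. Hence $|Du|\le C\,\W(\cdot,\infty)$ almost everywhere by~\eqref{eq:pointwise}, and (a) gives the upper bound.

For the lower bound, apply (c) to $v:=u-\sup_{B(x,2t)}u$. The sub-mean value property gives $\sup_{B(x,2t)}u-(u)_{B(x,4t)}\le Ct\,E(u;x,4t)$, and so $\fint_{B(x,2t)}|v|\le Ct\,E(u;x,4t)$. By Poincar\'e's inequality, it follows that $\mathcal M_k\mu\le C(\mathcal M|Du|)^k$. Inequality~(b) and the maximal theorem complete the proof.
\end{proof}

\end{document}
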